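\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\mbD}{\mathbf{D}}
\newcommand{\mbc}{\mathbf{c}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
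\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\msl}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title{A Ferrand--Obata Theorem for $(2,3,5)$ Conformal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a real-analytic $(2,3,5)$ distribution on a closed manifold with finite fundamental group either is covered by the flat model $S^2\times S^3$ or induces a conformal structure with compact conformal group. In the second case every nonzero almost Einstein scale has negative Einstein constant. Thus, of the three holonomy reductions described by Sagerschnig and Willse, only the one to $\mathrm{SU}(1,2)$ can occur. The main local ingredient holds for conformal structures of every dimension $n\geq3$ and every signature: a conformal transformation or conformal Killing field is linearizable at a fixed point unless the curvature vanishes there to infinite order. This extends a theorem of Frances and Melnick beyond Lorentzian signature. Finally, we show that the global statement fails for general conformal structures. In every signature $(p,q)$ with $p,q\geq3$ we construct a closed, simply connected, real-analytic conformal manifold that is not conformally flat and has an essential flow.
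\end{abstract}

\section{Introduction}

A group of conformal transformations is \emph{essential} if it preserves no metric in the conformal class. Lichnerowicz conjectured, and Obata \cite{Obata} and Ferrand \cite{Ferrand} proved, that the round sphere is the only closed Riemannian manifold with essential, or equivalently noncompact, conformal group. Schoen \cite{Schoen} obtained the analogue for strictly pseudoconvex CR manifolds, and Frances \cite{FrancesRankOne} for all parabolic geometries of real rank one.

Much less is known in higher rank. D'Ambra and Gromov \cite{DG} asked whether a closed pseudo-Riemannian manifold with essential conformal group must be conformally flat, and Alt \cite{Alt} raised the corresponding question for parabolic geometries. Frances \cite{Frances} gave real-analytic counterexamples on $S^1\times S^{n-1}$ in all signatures $(p,q)$ with $p,q\geq2$. On the positive side, Melnick and Pecastaing \cite{MP} proved that a closed, simply connected, real-analytic Lorentzian manifold has compact conformal group. This extends D'Ambra's theorem on isometry groups \cite{DAmbra}. D'Ambra also showed that compactness fails in higher signature, already for isometries.

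This article treats a class of conformal structures of signature $(2,3)$. A \emph{$(2,3,5)$ distribution} is a $2$-plane field $\mbD$ on a $5$-manifold $M$ such that $[\mbD,\mbD]$ has rank $3$ and $[\mbD,[\mbD,\mbD]]=TM$ \cite{Cartan}. Nurowski \cite{Nurowski} associated to it a conformal structure $\mbc_\mbD$, whose holonomy lies in the split group $\Gtwo$ when $\mbD$ is oriented. The flat model is $S^2\times S^3$, on which $\Gtwo$ acts by automorphisms and $\mathrm{SO}(3,4)$ acts conformally. Our main result says that this is the only source of noncompact symmetry.

\begin{theoremA}
Let $\mbD$ be a real-analytic $(2,3,5)$ distribution on a closed manifold $M$ with finite fundamental group. Then exactly one of the following holds:
\begin{enumerate}
\item The universal cover of $(M,\mbD)$ is isomorphic to the flat model.
\item $\mbD$ is not flat, and the groups $\Aut(M,\mbD)\subseteq\Conf(M,\mbc_\mbD)$ are compact.
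\end{enumerate}
In particular, if $\mbc_\mbD$ is essential then it is conformally flat.
\end{theoremA}

The difference between the two groups is governed by Einstein metrics. Hammerl and Sagerschnig \cite{HS} showed that the conformal Killing fields of $\mbc_\mbD$, modulo the symmetries of $\mbD$, correspond to almost Einstein scales. Sagerschnig and Willse \cite{SW} analyzed the geometry that such a scale determines. They found three cases, according to the sign of the Einstein constant, and gave nonflat examples of each. Globally the three cases behave differently.

\begin{theoremB}
In case {\rm(2)} of Theorem A, every nonzero almost Einstein scale of $\mbc_\mbD$ is Ricci-negative.
\end{theoremB}

Both theorems rest on a local result, which needs no special holonomy.

\begin{theoremC}
Let $(M,\mbc)$ be a smooth conformal manifold of any signature and of dimension $n\geq3$. Let $f$ be a local conformal transformation fixing a point $y$, or a conformal Killing field vanishing at $y$. Then $f$ is linear in suitable coordinates centered at $y$, or the curvature of the normal tractor connection vanishes to infinite order at $y$. In particular, if $(M,\mbc)$ is real-analytic and not conformally flat, then $f$ is analytically linearizable.
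\end{theoremC}

Frances and Melnick \cite{FM} proved this dichotomy for conformal Killing fields of real-analytic Lorentzian manifolds. In general signature they obtained a corresponding statement for smooth metrics when the derivative of the flow at $y$ is bounded. Zeros of higher order in parabolic geometries are studied in \cite{CM,KT}. One consequence of Theorem C is that the curved orbits $M_2$ and $M_0^\pm$ of \cite[Theorem D$_0$]{SW} are empty for every nonflat real-analytic distribution (Corollary \ref{cor:orbits}).

Our last result shows that simple connectivity and analyticity alone do not force an essential conformal structure to be flat.

\begin{theoremD}
For all $p,q\geq3$, the manifold $S^3\times S^{p+q-3}$ carries a real-analytic conformal structure of signature $(p,q)$ that is not conformally flat and admits an essential conformal flow.
\end{theoremD}

As in \cite{DAmbra,MP}, we prove compactness by studying a maximal abelian subgroup, whose orbits are tame by Gromov's theory of rigid structures \cite{Gromov}. The rest of the argument exploits one fact: the curvature is a tractor field of \emph{negative} conformal weight. We use this in three ways.
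\begin{itemize}
\item A tractor field of negative weight that is invariant under a nonlinearizable unipotent isotropy vanishes to infinite order (Section \ref{sec:local}). This is a formal counterpart of the vanishing of sections of negative bundles on rational curves, which is used for holomorphic Cartan geometries in \cite{BM}.
\item A curved orbit can accumulate only at points where the tractors of the symmetries fail to commute or have an eigenvalue with nonzero real part (Section \ref{sec:limits}).
\item A suitable attractor forces the conformal holonomy to be unipotent. The curvature then produces a finite invariant measure, which is incompatible with the attractor (Section \ref{sec:attractors}).
\end{itemize}
Sections \ref{sec:aut} and \ref{sec:einstein} prove Theorems A and B, and Section \ref{sec:examples} proves Theorem D. We do not know whether $\mbc_\mbD$ can be essential and nonflat when $\mbD$ is only smooth or $\pi_1(M)$ is infinite. Nor do we settle the simply connected problem for arbitrary conformal structures of signature $(2,q)$.

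All manifolds are assumed connected, and \emph{analytic} means real-analytic.

\section{Preliminaries}

We refer to \cite{CS} for parabolic geometry.

\subsection{Symmetries of parabolic geometries}

Let $(\mcG\to M,\omega)$ be a parabolic geometry of type $(G,P)$, with curvature $\kappa$ and tractor connection $\nabla$. Write $\mfg=\mfg_-\oplus\mfg_0\oplus\mfp_+$, and let $G_0<P$ be the Levi subgroup. Sections of the bundle associated to a $P$-module $\mathbb W$ are functions $f\colon\mcG\to\mathbb W$ with $f(up)=p^{-1}f(u)$. Put $\hat Z:=\omega^{-1}(Z)$ for $Z\in\mfg$. Then
\begin{equation}\label{eq:vertical}
\hat Bf=-B\cdot f,\qquad [\hat B,\hat Z]=\widehat{[B,Z]}\qquad (B\in\mfp,\ Z\in\mfg).
\end{equation}
The formula $D^kf(Z_1,\dots,Z_k):=\hat Z_1\cdots\hat Z_kf$ defines a section $D^kf$ of the bundle associated to $\bigotimes^k\mfg^*\otimes\mathbb W$. The section $f$ vanishes to infinite order at the point below $u$ iff $D^kf(u)=0$ for all $k\geq0$.

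The automorphisms form a Lie group acting freely on $\mcG$. An infinitesimal automorphism, or \emph{symmetry}, $\xi$ lifts to a vector field $\tilde\xi$ on $\mcG$ preserving $\omega$. It is determined by the value of the adjoint tractor $L_\xi:=\omega(\tilde\xi)$ at any one point, and it vanishes below $u$ iff $L_\xi(u)\in\mfp$. We have $\tilde\xi\,D^k\kappa=0$ for all $k$, and the structure equation gives
\begin{equation}\label{eq:killing}
\nabla L_\xi=-\kappa(\xi,\cdot\,),\qquad\qquad [L_\xi,L_\eta]=\kappa(\xi,\eta)\quad\text{if }[\xi,\eta]=0 .
\end{equation}
The Lie derivative along $\xi$ of a parallel tractor field $s$ is the parallel field $-L_\xi\cdot s$.

Suppose that $L_\xi(u)\in\mfg_0$, or that an automorphism maps $u$ to $up$ with $p\in G_0$. Then it is linear in the normal coordinates $\mfg_-\to M$ determined by $u$, where it acts by the adjoint representation.

We call a matrix \emph{hyperbolic} if it is diagonalizable over $\R$, and \emph{elliptic} if it is semisimple with imaginary eigenvalues.

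\subsection{Conformal structures}

For a conformal structure of signature $(p,q)$ let $\V=\R^{p+1,q+1}$ and $G=\mathrm O(\V)$, or $\mathrm{SO}(\V)$ in the oriented case. The group $P$ is the stabilizer of the ray through a null vector $X$. The $P$-module $\bbL:=\R X$ induces the density bundle $\mcE[-1]$, and the $n$th power of $\mcE[-1]$ is the bundle of volume densities. The group $P_+=\exp\mfp_+$ acts transitively on the null vectors $Y$ with $\langle X,Y\rangle=1$. For one such $Y$, $G_0$ is the stabilizer in $P$ of $\R Y$.

\begin{Lemma}\label{lem:weight}
There is a $G$-module $\U$ such that $\kappa$ takes values in $\U\otimes\bbL\subset\U\otimes\V$. If $\kappa(u)\neq0$ and $B\in\mfg$ annihilates $\kappa(u)\in\U\otimes\V$, then $B\in\mfp$.
\end{Lemma}

\begin{proof}
We have $(\mfg/\mfp)^*\cong(X^\perp/X)\otimes\bbL$. Wedging with $X$ embeds $\Lambda^2(X^\perp/X)\otimes\bbL$ in $\Lambda^3\V$, so $\Lambda^2(\mfg/\mfp)^*$ embeds in $\Lambda^3\V\otimes\bbL$. Take $\U=\Lambda^3\V\otimes\so(\V)$. If $k\neq0$ and $Bk\otimes X+k\otimes BX=0$, then $BX\in\R X$.
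\end{proof}

\subsection{Oriented $(2,3,5)$ distributions}\label{sec:235}

An oriented $(2,3,5)$ distribution $\mbD$ is equivalent to a regular, normal parabolic geometry of type $(\Gtwo,Q)$, where $Q=\Gtwo\cap P$ and $\V=\R^{3,4}$. Its extension to $\mathrm{SO}(3,4)$ is the normal Cartan geometry of $\mbc_\mbD$ \cite{Nurowski,HS}. So the two geometries have the same curvature, and Lemma \ref{lem:weight} holds for both. The distribution corresponds to a parallel tractor $3$-form $\Phi$, and its automorphisms are the conformal transformations preserving $\Phi$.

The Lie algebra of $\Gtwo$ is graded as $\mfg_{-3}\oplus\dots\oplus\mfg_{+3}$, with $\mfg_0\cong\gl(2,\R)$ and grading element $E$. The subalgebra $\msl(2,\R)\subset\mfg_0$ acts trivially on $\mfg_{\pm2}$, and by the standard representation on $\mfg_{\pm1}$ and $\mfg_{\pm3}$. An element of $\mfg_0$ with eigenvalues $a,b$ on $\mfg_{-1}$ has eigenvalues
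\begin{equation}\label{eq:weights}
a,\quad b,\quad a+b,\quad 2a+b,\quad a+2b
\end{equation}
on $\mfg_-$. The group $Q_+$ again acts transitively on the null vectors $Y$ with $\langle X,Y\rangle=1$. Regularity means that $\kappa$ takes values in the sum of the positive eigenspaces of $E$. The harmonic curvature is Cartan's quartic, a section of $S^4\mbD^*$, and it vanishes identically iff $\mbD$ is flat.

\subsection{Almost Einstein scales}

A nonzero almost Einstein scale of $\mbc_\mbD$ corresponds to a parallel standard tractor $\bbS\neq0$. We normalize it so that $\varepsilon:=-\langle\bbS,\bbS\rangle\in\{-1,0,1\}$; then $\varepsilon$ is the sign of the Einstein constant. The contraction $\bbK$ of $\bbS$ with $\Phi$ is a parallel adjoint tractor. It equals $L_\xi$ for a conformal Killing field $\xi$, and $\kappa(\xi,\cdot\,)=0$ by \eqref{eq:killing}. We use the following facts from \cite[Theorem B, Sections 3.1, 4.2 and 5.3]{SW}.
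\begin{enumerate}
\item[(E1)] $\bbK\cdot\Phi\neq0$ and $\bbK^2=\varepsilon\,\mathrm{id}+\bbS\otimes\bbS^\flat$. If $\varepsilon=0$, then $\bbK$ has rank $4$, $\ker\bbK\subset\im\bbK$, and the zero set of $\xi$ is the union of the curved orbits $M_2$ and $M_0^\pm$.
\item[(E2)] The stabilizer $\mfs$ of $\bbS$ in the Lie algebra of $\Gtwo$ has dimension $8$. For $\varepsilon=-1,0,1$ it is respectively $\mathfrak{su}(1,2)$, $\msl(2,\R)\ltimes\mfq_+$, $\msl(3,\R)$.
\item[(E3)] Every other parallel $3$-form that induces the same oriented conformal structure lies in the $1$-parameter family determined by $\Phi$ and some $\bbS$. If $\varepsilon=-1$, this family is a circle depending continuously on $\bbS$, and it is the orbit of $\Phi$ under the flow of $\xi$ whenever that flow is complete.
\end{enumerate}

\section{Fixed points of conformal transformations}\label{sec:local}

\subsection{Linearization}

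In this subsection $(M,\mbc)$ is any smooth conformal manifold of dimension $n\geq3$.

\begin{Lemma}\label{lem:triple}
Let $N\in\so(\V)$ be nilpotent and $X\in\ker N\cap\im N$. Then there is an $\msl_2$-triple $(N,H,F)$ in $\so(\V)$ such that $HX=mX$ for an integer $m\geq1$.
\end{Lemma}

\begin{proof}
Choose any triple $(N,H,F)$ and decompose $\V=\bigoplus_\ell S^\ell\otimes W_\ell$ orthogonally, where $S^\ell$ is irreducible with highest weight vector $v_\ell$ of weight $\ell$. Then $X=\sum_{\ell\geq m}v_\ell\otimes x_\ell$ with $x_m\neq0$, and $m\geq1$ because $X\in\im N$.

Let $\ell>m$ be least with $x_\ell\neq0$. There is an $N$-equivariant embedding $S^m\to S^\ell$ sending $v_m$ to $v_\ell$. Let $\varphi$ be its tensor product with a linear map $W_m\to W_\ell$ sending $x_m$ to $x_\ell$, extended by zero to $\V$. Then $B:=\varphi-\varphi^*\in\so(\V)$ commutes with $N$, has $H$-weight $\ell-m>0$, and sends $v_m\otimes x_m$ to $v_\ell\otimes x_\ell$. So $e^{-B}X$ equals $v_m\otimes x_m$ modulo terms of weight greater than $\ell$. After finitely many such steps we obtain an element of $\mathrm{SO}(\V)$ that centralizes $N$ and sends $X$ to $v_m\otimes x_m$. Conjugate the triple by its inverse.
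\end{proof}

\begin{Proposition}\label{prop:vanish}
Let $u\in\mcG$, and let $N\in\mfp$ be nilpotent with $N\cdot D^k\kappa(u)=0$ for all $k$. If $X\in\im N$, then $D^k\kappa(u)=0$ for all $k$.
\end{Proposition}

\begin{proof}
Take the triple of Lemma \ref{lem:triple}, so that $N,H\in\mfp$. Fix $j$ and let $f=D^j\kappa$. By Lemma \ref{lem:weight}, $f$ takes values in $\U'\otimes\bbL$, where $\U'=\bigotimes^j\mfg^*\otimes\U$ is a $G$-module. Identify $\U'\otimes\bbL$ with $\U'$. Then $N$ acts as it does on $\U'$, while $H$ acts as $H'+m$, where $H'$ is its action on $\U'$.

Put $f_k:=(\hat F^kf)(u)$. The hypothesis gives $(\hat N\hat F^kf)(u)=0$ for all $k\geq0$, and in particular $Nf_0=0$. By \eqref{eq:vertical},
\[
\hat N\hat F^k=\hat F^k\hat N+k\hat F^{k-1}(\hat H-k+1),
\]
and therefore $Nf_k=-k(H+k-1)f_{k-1}$. Since $N^{k-1}H=(H-2k+2)N^{k-1}$, induction gives
\begin{equation}\label{eq:recursion}
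N^kf_k=(-1)^kk!\,H(H-1)\cdots(H-k+1)f_0 .
\end{equation}

Suppose the component $v$ of $f_0$ of $H'$-weight $\ell$ is nonzero. It is a highest weight vector, so $\ell\geq0$ and $v\notin\im N^{\ell+1}$. On the other hand, the weight $\ell$ component of \eqref{eq:recursion} for $k=\ell+1$ shows that
\[
(\ell+m)(\ell+m-1)\cdots m\;v\in\im N^{\ell+1}.
\]
As $m\geq1$, this is a contradiction. Hence $f(u)=f_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $u$ lie over $y$. If $f$ is a transformation, write $f(u)=up$ with $p\in P$; if it is a vector field, put $p:=L_f(u)\in\mfp$. In either case $p$ preserves every $D^k\kappa(u)$, and so do the factors of its Jordan decomposition. Let $p_s$ be the semisimple part. Let $N$ be the logarithm of the unipotent part, or the nilpotent part, respectively.

Assume that $\kappa$ does not vanish to infinite order at $y$. By Proposition \ref{prop:vanish}, $X\notin\im N=(\ker N)^\perp$. So $\ker N\cap X^\perp$ is a $p_s$-invariant hyperplane in $\ker N$, and it has a $p_s$-invariant complement $\R Y$ with $\langle X,Y\rangle=1$. If $Y$ is not null, then $p_s$ acts trivially on both $X$ and $Y$, and we replace $Y$ by $Y-\frac12\langle Y,Y\rangle X$. Thus $p$ preserves a null line transverse to $X^\perp$. After changing $u$ by an element of $P_+$, $p$ lies in $G_0$ or $\mfg_0$, and $f$ is linear in normal coordinates. These coordinates are analytic if $\mbc$ is.
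\end{proof}

A nonzero element of $\mathfrak{co}(2,3)$ has rank at least $2$: either it is skew, or its kernel is isotropic. Theorem C therefore has the following consequence.

\begin{Corollary}\label{cor:rank}
On a nonflat analytic conformal manifold of signature $(2,3)$, the linear part of a nonzero conformal Killing field at a zero has rank at least $2$.
\end{Corollary}

\subsection{Consequences for $(2,3,5)$ distributions}

\begin{Corollary}\label{cor:orbits}
Let $\mbD$ be an oriented $(2,3,5)$ distribution with a nonzero Ricci-flat almost Einstein scale. Then $\kappa$ vanishes to infinite order along the curved orbits $M_2$ and $M_0^\pm$. If $\mbD$ is analytic and not flat, then these orbits are empty and $\xi$ vanishes nowhere.
\end{Corollary}

\begin{proof}
At a zero of $\xi$ the nilpotent element $\bbK$ lies in $\mfp$, so $X\in\ker\bbK\subset\im\bbK$ by (E1). Apply Proposition \ref{prop:vanish}.
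\end{proof}

\begin{Lemma}\label{lem:isotropy}
Let $\mbD$ be an oriented, analytic, nonflat $(2,3,5)$ distribution, and let $\eta\neq0$ be a symmetry of $\mbD$ vanishing at $y$. Then $L_\eta(u)\in\mfg_0\cong\gl(2,\R)$ for some $u$ over $y$. This element is elliptic, nilpotent, or hyperbolic with eigenvalues satisfying $ab\leq0$. Any abelian algebra of symmetries vanishing at $y$ has dimension at most $1$.
\end{Lemma}

\begin{proof}
The proof of Theorem C provides an invariant null line transverse to $X^\perp$, and we move it to standard position with $Q_+$. This gives the first claim.

Suppose $a$ and $b$ both have negative real part. By \eqref{eq:weights} the flow of $\eta$ contracts a neighborhood of $y$, and its derivative tends to $0$. The Cartan quartic is an invariant section of $S^4\mbD^*$, so it vanishes near $y$, and hence everywhere. This is excluded. The same applies to $-\eta$, and the second claim follows.

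Consequently the symmetries vanishing at $y$ embed in $\gl(\mbD_y)$, and the image does not contain the identity. Every $2$-dimensional abelian subalgebra of $\gl(2,\R)$ contains the identity.
\end{proof}

\section{Orbits of abelian symmetry groups}\label{sec:orbits}

Throughout Sections \ref{sec:orbits}--\ref{sec:einstein}, until the final subsection, $M$ is closed and simply connected, and $\mbD$ is analytic and \emph{not flat}. Fix an orientation of $\mbD$. In this section $(\mcG,\omega)$, of type $(G,P)$, denotes the Cartan geometry either of $\mbD$ or of $\mbc_\mbD$.

Let $A$ be a maximal connected abelian subgroup of its automorphism group. It is closed, so $A=T\times\R^d$ for a torus $T$. We write $\mfa$, $\mft$ for the Lie algebras, and $\mfa_x$, $\mft_x$ for the isotropy algebras at $x$.

\subsection{Tameness}

We use two results on analytic Cartan geometries. The first is Gromov's Frobenius theorem \cite{Gromov}, in the form proved by Melnick \cite{Melnick}. It says that for compact $M$ there is an $r$ with the following property: at every $u\in\mcG$, the kernel of the differential of $j:=(\kappa,D\kappa,\dots,D^r\kappa)$ consists of the values of lifts of local symmetries. The second is that local symmetries extend to all of $M$ when $M$ is simply connected \cite{Amores,Gromov}.

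Choose a basis $\xi_1,\dots,\xi_k$ of $\mfa$ and put
\[
J:=(j,L_{\xi_1},\dots,L_{\xi_k}).
\]
This map is $A$-invariant and $P$-equivariant. By Lemma \ref{lem:weight} we may regard it as taking values in a $G$-module. The next proposition is essentially due to Gromov; compare \cite{DAmbra,MP}. For semianalytic sets see \cite{BiMi}.

\begin{Proposition}\label{prop:tame}
Let $u\in\mcG$ lie over $x$.
\begin{enumerate}
\item The $A$-orbits in $\mcG$ are the components of the level sets of $J$, and so are closed. The map $\eta\mapsto L_\eta(u)$ identifies $\mfa_x$ with the annihilator of $J(u)$ in $\mfp$. The stabilizer $A_x$ has finitely many components.
\item The $A$-orbits in $M$ are semianalytic embedded submanifolds. Every nonempty closed invariant set contains a compact orbit.
\item The orbit $Ax$ is compact iff $\mfa=\mft+\mfa_x$, and then $Ax=Tx$.
\item The automorphism group has finitely many components.
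\end{enumerate}
\end{Proposition}

\begin{proof}
For symmetries $\zeta,\xi$ we have $\tilde\zeta\,L_\xi=L_{[\zeta,\xi]}$. So $\ker d_uJ$ consists of the values of the symmetries that centralize $\mfa$, and by maximality these are the elements of $\mfa$. This gives the first two statements of (1). The group $A_x$ embeds as an open subgroup of the stabilizer of $J(u)$ in $P$, which has finitely many components because it is algebraic up to finite index.

The orbit $P\cdot J(u)$ is semialgebraic and embedded, and $J$ has constant rank. So the projection of $J^{-1}(P\cdot J(u))$ to $M$ is a semianalytic submanifold, and its components, which are finite in number, are $A$-orbits. The frontier of a semianalytic set has smaller dimension than the set. Hence an orbit of least dimension in a closed invariant set is compact. This proves (2).

Since $A_x$ has finitely many components, its projection to $\R^d$ is a linear subspace, which gives (3).

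The same reasoning applied to $j$ shows that a level set of $j$ has finitely many components, each of them an orbit of the identity component of the automorphism group. The full group acts freely on this level set, which gives (4).
\end{proof}

\subsection{Limits of noncompact orbits}\label{sec:limits}

\begin{Lemma}\label{lem:transport}
Let $u$ lie over $x$. Let $a(s)$ be a smooth path in $A$, defined on an interval, with $a(s_0)=1$ and such that the curve $a(s)x$ has finite length. Let $g(s)\in G$ solve
\[
g^{-1}g'=L_{a'(s)}(u),\qquad g(s_0)=1 .
\]
Then $(a(s)u)\,g(s)^{-1}$ stays in a compact subset of $\mcG\times_PG$, and $g(s)\cdot J(u)$ is bounded.
\end{Lemma}

\begin{proof}
Here $a'(s)$ is viewed as an element of $\mfa$, and length refers to any Riemannian metric on $M$. Since $A$ is abelian, $\omega$ takes the value $L_{a'(s)}(u)$ on the velocity of $a(s)u$. So $(a(s)u)g(s)^{-1}$ is horizontal for the principal connection extending $\omega$. It lies over a curve of finite length, so it is relatively compact. The $G$-equivariant extension of $J$ takes the value $g(s)\cdot J(u)$ on it.
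\end{proof}

\begin{Proposition}\label{prop:imaginary}
Suppose $\kappa(x)\neq0$ and $\mfa_x=0$, and let $y$ lie in the closure of $Ax$. If the tractors $L_\zeta(y)$, $\zeta\in\mfa$, commute and have only imaginary eigenvalues, then $y\in Ax$.
\end{Proposition}

\begin{proof}
The trace of any product of the $L_\zeta$ is a continuous $A$-invariant function on $M$, so it has the same value at $x$ and at $y$. The traces of a representation of an associative algebra over $\C$ determine its composition factors. Hence, for $u$ over $x$, the matrices $L_\zeta(u)$ are upper triangular with imaginary diagonal in some basis of $\V_\C$.

By the curve selection lemma there is an analytic arc $\gamma\colon[0,1]\to M$ with $\gamma(0)=y$ and $\gamma((0,1])\subset Ax$. We may assume $x=\gamma(1)$. Write $\gamma(s)=a(s)x$ for $s>0$, and define $g(s)$ as in Lemma \ref{lem:transport}. Then $g(s)=c(s)n(s)$, where $c(s)$ is diagonal and unitary and $n(s)$ lies in the group $\mathcal N$ of unipotent upper triangular matrices.

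Let $w$ be the pair consisting of $J(u)$ and the tensor that defines $G$, namely $\Phi$ or the tractor metric. Regard $w$ as an element of a sum of tensor powers of $\V$. Then $n(s)\cdot w$ is bounded. An element of $\gl(\V)$ that annihilates $w$ lies in $\mfg$, hence in $\mfp$ by Lemma \ref{lem:weight}, and hence is zero by Proposition \ref{prop:tame}(1). The same then holds in $\gl(\V_\C)$, so $w$ has trivial stabilizer in $\mathcal N$.

Orbits of unipotent groups in affine space are closed \cite{Rosenlicht}. So the orbit map $\mathcal N\to\mathcal N\cdot w$ is proper, and $n(s)$ is bounded. Thus $g(s)$ is relatively compact in $G$. By Lemma \ref{lem:transport}, $a(s)u$ converges in $\mcG$ along some sequence $s\to0$. The limit lies over $y$, and it belongs to the closed set $Au$.
\end{proof}

\subsection{Hyperbolic orbits and attractors}\label{sec:attractors}

In the next two lemmas suppose $A=T\times\R$. Let $\xi$ generate the second factor, with flow $\varphi_t$. By Proposition \ref{prop:tame}(3), an orbit is compact iff some $\eta\in\xi+\mft$ vanishes on it.

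\begin{Lemma}\label{lem:converge}
If $Ax$ is not compact, then $\mfa_x\subset\mft$, and $\varphi_t(Tx)$ converges to a compact orbit as $t\to+\infty$. The same holds as $t\to-\infty$.
\end{Lemma}

\begin{proof}
By Proposition \ref{prop:tame} we have $A_x\subset T$, and $Ax$ is an embedded copy of $Tx\times\R$. The half $t>0$ is a component of $Ax\setminus Tx$, so it is semianalytic. Let $y$ be a limit point of $\varphi_t(x)$ as $t\to+\infty$. Curve selection gives a continuous arc in this half that converges to $y$, and $t\to+\infty$ along the arc. Hence $\varphi_t(Tx)\to Ty$. The limit is invariant under $\varphi_t$, so it is an $A$-orbit.
\end{proof}

Call a compact orbit $Ty$ \emph{hyperbolic} if some $\eta\in\xi+\mft$ vanishes on it and $L_\eta(y)$ is hyperbolic. This $\eta$ is unique, since an element of $\mft_y$ has elliptic tractor at $y$. Call the orbit \emph{attracting} if, in addition, the linear part of $\eta$ has no positive eigenvalue.

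\begin{Lemma}\label{lem:saddle}
The union of the hyperbolic orbits has measure zero. So does the set of points $x$ for which $\varphi_t(Tx)$ converges, as $t\to+\infty$, to a hyperbolic orbit that is not attracting. If $\varphi_t(Tx)$ converges to an attracting orbit, then the forward orbit of $x$ under the corresponding field $\eta$ has finite length.
\end{Lemma}

\begin{proof}
Let $Z$ be the component of the zero set of $\eta$ that contains a given hyperbolic orbit. By \eqref{eq:killing}, $L_\eta$ is parallel along $Z$. So near each point of $Z$ the field $\eta$ is linear and diagonal, with the same eigenvalues. Thus $Z$ is a compact, $T$-invariant, normally hyperbolic submanifold of zeros, of positive codimension.

By the stable manifold theorem \cite{HPS}, a forward $\eta$-orbit that stays close to $Z$ lies in the stable manifold of $Z$ and converges exponentially to a point of $Z$. A full $\eta$-orbit that stays close to $Z$ lies in $Z$. In particular every compact $A$-orbit close to $Z$ is contained in $Z$, so only countably many such submanifolds $Z$ occur. The stable manifold of $Z$ has positive codimension if there is a positive eigenvalue.
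\end{proof}

\begin{Proposition}\label{prop:attractor}
Let $\eta\neq0$ be a conformal Killing field of $\mbc_\mbD$. Suppose that near a zero $y$ it is linear and diagonal, with no positive eigenvalue. Then the pullback of the $2$-form $\kappa$ to the zero set of $\eta$ does not vanish identically near $y$. In particular, this zero set has dimension at least $2$.
\end{Proposition}

\begin{proof}
Suppose the pullback vanishes. Let $\psi_t$ be the flow of $\eta$, and let $\Psi_t$ be its action on the tractor fiber at $y$. Choose a small coordinate ball $U$ centered at $y$ with $\psi_t(U)\subset U$ for $t\geq0$. On $U$, $\psi_t$ converges smoothly to the linear projection $\pi$ onto the zero set.

By the Ambrose--Singer theorem, the holonomy algebra of $\nabla$ over $U$ is spanned by the elements $R=\Pi_\gamma^{-1}\kappa(v,w)\Pi_\gamma$. Here $\Pi_\gamma$ is parallel transport along a path $\gamma$ in $U$ starting at $y$. As $t\to+\infty$,
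\[
\Psi_tR\Psi_t^{-1}=\Pi_{\psi_t\gamma}^{-1}\,\kappa(d\psi_tv,d\psi_tw)\,\Pi_{\psi_t\gamma}\longrightarrow\Pi_{\pi\gamma}^{-1}\,\kappa(d\pi\,v,d\pi\,w)\,\Pi_{\pi\gamma}=0 .
\]
So every element of this algebra has conjugates tending to $0$, and is therefore nilpotent. The connection is analytic, so this is the holonomy algebra $\mathfrak h$ of $M$ \cite[Section II.10]{KN}. The holonomy group is connected because $M$ is simply connected.

Let $\mcU$ be the tractor bundle of the module $\U$ of Lemma \ref{lem:weight}. Define parallel subbundles by $\mcU^0=\mcU$ and $\mcU^{i+1}=\mathfrak h\cdot\mcU^i$. They are preserved by $\psi_t$, they are eventually zero by Engel's theorem, and each quotient $\mcU^i/\mcU^{i+1}$ is trivialized by parallel sections.

Let $i$ be largest such that $\kappa$ is a section of $\mcU^i\otimes\mcE[-1]$. Project $\kappa$ to the quotient and take its components in a parallel frame. They span a nonzero, finite-dimensional, $\psi_t$-invariant space $\mathcal S$ of analytic sections of $\mcE[-1]$. The flow preserves the norm $(\int_M|s|^5)^{1/5}$ on $\mathcal S$, and therefore it preserves an inner product on $\mathcal S$. If $s_1,\dots,s_m$ is an orthonormal basis, then
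\[
\nu:=(s_1^2+\dots+s_m^2)^{5/2}
\]
is a $\psi_t$-invariant measure with continuous density. By analyticity $\nu(U)>0$. But $\nu(U)=\nu(\psi_tU)\to0$, a contradiction.
\end{proof}

\section{The automorphism group of the distribution}\label{sec:aut}

\begin{Lemma}\label{lem:torus}
A torus acting locally freely on a closed, simply connected $5$-manifold has dimension at most $1$.
\end{Lemma}

\begin{proof}
Suppose a $2$-torus acts locally freely. The quotient is a closed orientable $3$-orbifold. Its first de Rham cohomology injects into $H^1(M;\R)=0$, so its second cohomology vanishes by Poincar\'e duality. Let $\alpha$ be a component of a connection form. Then $d\alpha=d\beta$ for a basic form $\beta$, and the closed form $\alpha-\beta$ has a nonzero period on the orbit of a circle subgroup. This is impossible.
\end{proof}

The next lemma concerns a symmetry that commutes with a nilpotent isotropy. Together with Proposition \ref{prop:imaginary}, it prevents orbits from spiraling into a circle of zeros, as they do for unipotent flows on Hopf manifolds.

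\begin{Lemma}\label{lem:nohopf}
Let $\eta$ and $\tau$ be commuting symmetries of $\mbD$. Suppose that $\eta\neq0$ vanishes at $y$ with nilpotent linear part, and that $\tau(y)$ lies in the image of this linear part. Then $L_\tau(y)$ is nilpotent.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:isotropy}, choose $u$ over $y$ with $N:=L_\eta(u)\in\mfg_0$, and complete $N$ to a triple $(N,H,F)$ in $\msl(2,\R)\subset\mfg_0$. By Section \ref{sec:235}, the centralizer of $N$ in the Lie algebra of $\Gtwo$ is
\[
\mfg_{-2}\oplus\R E\oplus\mfg_{+2}\oplus\mathfrak z_+,
\]
where $\mathfrak z_+$ is its part of positive $H$-weight. The element $B:=L_\tau(u)$ lies in this centralizer by \eqref{eq:killing}. The hypothesis on $\tau(y)$ says that $B$ has no component in $\mfg_{-2}$. So $B=cE+B_2+B_+$ with $B_2\in\mfg_{+2}$ and $B_+\in\mathfrak z_+$. If $c=0$, then $B$ is nilpotent.

Suppose $c\neq0$. Changing $u$ by an element of $\exp\mfg_{+2}$, we can arrange that $B_2=0$ without changing $N$. Put $f_k:=D^k\kappa(u)$, computed in the geometry of type $(\Gtwo,Q)$. These tensors are not all zero. They are annihilated by $N$, so only nonnegative $H$-weights occur in them. Let $\ell$ be the least weight that occurs in any $f_k$, and let $f_k^\ell$ be the component of $f_k$ of that weight.

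Since $\tau$ is a symmetry, $(\hat BD^k\kappa)(u)=0$. That is,
\[
c\,E\cdot f_k=f_{k+1}(B_+,\,\cdot\,,\dots,\cdot\,).
\]
All $H$-weights on the right exceed $\ell$. Hence $E\cdot f_k^\ell=0$ for all $k$.

Take the least $k$ with $f_k^\ell\neq0$. By \eqref{eq:vertical}, the restriction of $f_k$ to $\mfq$ in any one argument is a $G_0$-equivariant linear function of $f_{k-1}$. Since $f_{k-1}^\ell=0$, the tensor $f_k^\ell$ vanishes whenever an argument lies in $\mfq$. So it belongs to the tensor product of $\bigotimes^k(\mfg/\mfq)^*$ with the space of regular curvature values. All eigenvalues of $E$ on this space are positive, which contradicts $E\cdot f_k^\ell=0$.
\end{proof}

\begin{Theorem}\label{thm:aut}
The group $\Aut(M,\mbD)$ is compact.
\end{Theorem}

\begin{proof}
Suppose not. By Proposition \ref{prop:tame}(4) its identity component is noncompact, so it contains a closed subgroup isomorphic to $\R$. Let $A=T\times\R^d$, $d\geq1$, be a maximal connected abelian subgroup containing this one.

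\emph{Step 1: the group $A$.} On a compact orbit we have $\mfa=\mft+\mfa_y$, and $\dim\mfa_y\leq1$ by Lemma \ref{lem:isotropy}. Hence $d=1$, and $\mft_y=0$ on every compact orbit. The zero set of a nonzero element of $\mft$ is closed and $A$-invariant, and it contains no compact orbit, so it is empty. Thus $T$ acts locally freely, and $\dim T\leq1$ by Lemma \ref{lem:torus}. Let $\xi$ generate the factor $\R$, and let $\tau$ generate $T$ if $T$ is nontrivial.

The union $C$ of the compact orbits is the zero set of $\xi$ if $T$ is trivial, and of $\xi\wedge\tau$ otherwise. If $C=M$, then $\xi=h\tau$ for a function $h$. In that case $\xi-h(y)\tau$ has linear part of rank at most $1$ at $y$, contradicting Corollary \ref{cor:rank}. So $C$ is a proper analytic subset. The zero set of $\kappa$ is also a proper analytic subset. Hence almost every $x$ has a noncompact orbit and satisfies $\kappa(x)\neq0$ and $\mfa_x=0$. Call such points \emph{generic}.

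Let $Ty$ be a compact orbit, and let $\eta\in\xi+\mft$ vanish on it. If $L_\eta(y)$ were elliptic, then $\eta$ would generate a circle and so would lie in $\mft$. By Lemma \ref{lem:isotropy}, $L_\eta(y)$ is therefore nilpotent or hyperbolic.

\emph{Step 2: no generic orbit converges to an orbit of nilpotent type.} Suppose that $x$ is generic, that $\varphi_t(Tx)\to Ty$ as $t\to+\infty$, and that $L_\eta(y)$ is nilpotent. Let $N$ be the linear part of $\eta$ at $y$.

If $T$ is trivial, or if $\tau(y)\in\im N$, then the tractors $L_\zeta(y)$, $\zeta\in\mfa$, commute by \eqref{eq:killing} and are nilpotent by Lemma \ref{lem:nohopf}. This contradicts Proposition \ref{prop:imaginary}.

Otherwise, in coordinates in which $\eta$ is linear, there is a hyperplane that contains $\im N$ and is transverse to $\tau(y)$. The field $\eta$ is tangent to it. Let $\Sigma$ be a small closed ball in this hyperplane, centered at $y$ and meeting $Ty$ only there. For large $t$, the set $\varphi_t(Tx)$ contains an interior point $x'$ of $\Sigma$ whose forward $\eta$-orbit stays too close to $Ty$ to reach $\partial\Sigma$. This orbit is bounded and polynomial in time, so it is constant. That contradicts $\mfa_{x'}=0$.

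\emph{Step 3: conclusion.} By Lemma \ref{lem:converge} and Step 2, every generic orbit converges to a hyperbolic orbit. By Lemma \ref{lem:saddle}, some hyperbolic orbit is attracting. At most one of the numbers \eqref{eq:weights} vanishes, so the zero set of the corresponding field $\eta$ has dimension at most $1$ near this orbit. This contradicts Proposition \ref{prop:attractor}.
\end{proof}

\section{Almost Einstein scales and the conformal group}\label{sec:einstein}

Suppose now that $\mbc_\mbD$ has a nonzero almost Einstein scale with $\varepsilon\in\{0,1\}$, and let $\xi$ be the conformal Killing field with $L_\xi=\bbK$. By (E1), $\bbK$ is hyperbolic if $\varepsilon=1$, and nilpotent with Jordan blocks of sizes $3,2,2$ if $\varepsilon=0$. We derive a contradiction in each case.

\subsection{The abelian group}

Let $A$ be a maximal connected abelian subgroup of $\Conf(M,\mbc_\mbD)$ containing the flow of $\xi$. From here on we apply Section \ref{sec:orbits} to the conformal Cartan geometry.

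\begin{Lemma}\label{lem:A}
We have $A=T\times\R$, where $\xi$ generates the second factor, $T\subset\Aut(M,\mbD)$, and $L_\tau\in\mfs$ for all $\tau\in\mft$. On each compact orbit $Ty$ there vanishes some $\eta\in\xi+\mft$ such that $L_\eta(y)$ is hyperbolic if $\varepsilon=1$, and nilpotent if $\varepsilon=0$.
\end{Lemma}

\begin{proof}
In both cases the centralizer of $\bbK$ in $\so(3,4)$ has dimension $9$. By (E1) and (E2) it is therefore $\mfs\oplus\R\bbK$. Let $\zeta\in\mfa$. By \eqref{eq:killing}, $L_\zeta$ commutes with $\bbK$, so for some constant $c$ the tractor of $\zeta-c\xi$ lies in $\mfs$ at a chosen point. The Lie derivative of $\Phi$ along $\zeta-c\xi$ is parallel and vanishes at that point. So $\zeta-c\xi$ is a symmetry of $\mbD$, and its tractor lies in $\mfs$ everywhere.

By Theorem \ref{thm:aut}, the identity component $T$ of $A\cap\Aut(M,\mbD)$ is a torus. The group $A$ is not compact, since $e^{t\bbK}\cdot\Phi$ is unbounded. This proves the first statement.

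On a compact orbit some $\eta\in\xi+\mft$ vanishes, and $L_\eta(y)=\bbK+B$ with $B\in\mfs$. By Proposition \ref{prop:tame}(1), the tractors of $\mfa_y$ at $y$ form an algebra closed under real Jordan decomposition. Replace $L_\eta(y)$ by its hyperbolic part if $\varepsilon=1$, and by its nilpotent part if $\varepsilon=0$. The result again lies in $\bbK+\mfs$.
\end{proof}

\subsection{The Ricci-positive case}

Let $\varepsilon=1$. All compact orbits are hyperbolic. Apply Lemmas \ref{lem:converge} and \ref{lem:saddle} to $\xi$ and to $-\xi$. For almost every $x$, the set $\varphi_t(Tx)$ converges to an orbit that is attracting for $\xi$ as $t\to+\infty$, and to one that is attracting for $-\xi$ as $t\to-\infty$.

Let $Ty$ be such a limit orbit, $\eta\in\xi+\mft$ the field vanishing on it, and $Z$ the zero set of $\eta$ near $y$. The linear part of $\eta$ is a conformal endomorphism with nonzero trace. So its kernel is isotropic, and $\dim Z\leq2$. The field $\xi$ is tangent to $Z$ and satisfies $\kappa(\xi,\cdot\,)=0$. If $\xi(y)\neq0$, then $\kappa$ pulls back to zero on $Z$ near $y$, contrary to Proposition \ref{prop:attractor}.

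Hence $\xi(y)=0$, and $\eta-\xi\in\mft_y$. The tractor of $\eta-\xi$ at $y$ is elliptic, and it is also a difference of commuting hyperbolic elements. So $\eta=\xi$.

By Lemma \ref{lem:saddle}, the curve $\varphi_t(x)$, $t\in\R$, therefore has finite length for almost every $x$. For $u$ over such an $x$, Lemma \ref{lem:transport} shows that $e^{t\bbK}\cdot\kappa(u)\in\U\otimes\V$ is bounded for $t\in\R$. As $\bbK$ is hyperbolic, it annihilates $\kappa(u)$. By Lemma \ref{lem:weight}, either $\kappa(x)=0$ or $\xi(x)=0$. Both conditions define sets of measure zero, so we have a contradiction.

\subsection{The Ricci-flat case}

Let $\varepsilon=0$. By Corollary \ref{cor:orbits}, $\xi$ vanishes nowhere. So compact orbits have positive dimension, and the field $\eta$ of Lemma \ref{lem:A} is never equal to $\xi$. We claim that there is a point $y_0$ whose $A$-orbit is a circle, and a neighborhood $U$ of $y_0$, with the following property:
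\begin{itemize}
\item[$(*)$] If $x\in U$ and $Ty$ is a compact orbit in the closure of $Ax$, then the tractors $L_\zeta(y)$, $\zeta\in\mfa$, commute and have only imaginary eigenvalues.
\end{itemize}

Suppose first that $T$ acts locally freely. Then $\dim T=1$ by Lemma \ref{lem:torus}. On each compact orbit, $\mfa$ is spanned by $\xi$ and $\eta$, whose tractors are nilpotent and commute. So we may take $y_0$ on any compact orbit, and $U=M$.

Otherwise some nonzero $\rho\in\mft$ vanishes at a point $y_0$. Its linear part is elliptic. By \eqref{eq:weights}, the component of its zero set through $y_0$ is a circle. This circle is $A$-invariant and $\xi$ has no zeros, so it is a compact $A$-orbit, and hence a $T$-orbit. Lemma \ref{lem:isotropy} gives $\dim\mft_{y_0}=1$, so $\dim T=2$.

Let $U$ be the set on which the $A$-invariant function $\tr(L_\rho^2)$ is negative. It contains $y_0$. Let $y$ be as in $(*)$. The $3$-dimensional space $\mfa$ contains the independent elements $\xi$ and $\eta$, both of which insert trivially into $\kappa(y)$. So the $L_\zeta(y)$ commute, by \eqref{eq:killing}. An element of $\mfs=\msl(2,\R)\ltimes\mfq_+$ has eigenvalues $0,0,0,\pm\lambda,\pm\lambda$ on $\V$, where $\pm\lambda$ are the eigenvalues of its image in $\msl(2,\R)$. Since $\tr(L_\rho^2)(y)<0$, the image of $L_\rho(y)$ is nonzero and elliptic. The images of all $L_\tau(y)$, $\tau\in\mft$, commute with it, and so are elliptic too. As $\bbK$ is nilpotent, this proves $(*)$.

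A dense set of points $x\in U$ satisfies $\kappa(x)\neq0$ and $\mft_x=0$. If such a point had a noncompact orbit, then $\mfa_x=0$, and $(*)$ would contradict Proposition \ref{prop:imaginary}. So these points have compact orbits, along which $\xi$ is tangent to the $T$-orbits. By continuity, $\xi$ annihilates every smooth $T$-invariant function near $y_0$.

Apply this to the squared distance from the circle $Ty_0$ in a $T$-invariant Riemannian metric. The linear part $N$ at $y_0$ of the field $\eta$ of Lemma \ref{lem:A} preserves the Hessian of this function. So $N$ induces a skew endomorphism of the Euclidean normal space of the circle. This endomorphism is nilpotent, hence zero. Thus $N$ has rank at most $1$, contradicting Corollary \ref{cor:rank}.

\subsection{Proofs of Theorems A and B}

Let $(M,\mbD)$ be as in Theorem A. Almost Einstein scales lift to the universal cover $\widetilde M$, which is closed. Moreover $\Conf(M)$ is a quotient of the normalizer of the deck group in $\Conf(\widetilde M)$, and this normalizer is closed. So we may assume that $M$ is simply connected.

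If $\mbD$ is flat, its developing map to $\Gtwo/Q=S^2\times S^3$ is a local isomorphism of closed, simply connected manifolds, and hence an isomorphism.

If $\mbD$ is not flat, the two preceding subsections show that every nonzero almost Einstein scale has $\varepsilon=-1$. This proves Theorem B. It also shows that the tractor metric is definite on the space of parallel standard tractors, so that the normalized ones form a compact set.

By (E3), the set $\mathcal F$ of parallel $3$-forms that induce the oriented structure $\mbc_\mbD$ is compact, and the orientation-preserving conformal group acts transitively on $\mathcal F$. The stabilizer of $\Phi$ is compact by Theorem \ref{thm:aut}. Hence $\Conf(M,\mbc_\mbD)$ is compact. By averaging, it preserves a metric in $\mbc_\mbD$. This proves Theorem A. \qed

\section{Examples}\label{sec:examples}

Frances's examples \cite{Frances} are Hopf manifolds, whose fundamental group is generated by a dilation. To prove Theorem D we take a bundle of Hopf manifolds over $S^2$ in which the circle of dilations is twisted by the Hopf fibration, so that it becomes contractible. The directions of the base are made isotropic, as in the Riemann extensions of Patterson and Walker \cite{PW}.

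\begin{proof}[Proof of Theorem D]
On $S^3=\mathrm{SU}(2)$ choose a left-invariant vector field $e$, a left-invariant real $1$-form $\alpha$, and a nonzero left-invariant complex $1$-form $\theta$, such that
\[
\alpha(e)=1,\qquad\theta(e)=0,\qquad\mathcal L_e\alpha=0,\qquad\mathcal L_e\theta=i\theta .
\]
The flow of $e$ is periodic. Let
\[
\mathcal Y:=S^3\times\big((\C\oplus\R\oplus\R\oplus\R^{p-3,q-3})\setminus\{0\}\big),
\]
with points $(h,w,u,v,z)$. Define
\[
Dw:=dw-(2+i)w\alpha,\qquad Du:=du-u\alpha,\qquad Dv:=dv-v\alpha,\qquad Dz:=dz-z\alpha,
\]
and
\[
g:=\operatorname{Re}(\bar\theta\,Dw)+Du\,Dv+\langle Dz,Dz\rangle .
\]

Consider the flow
\[
F_t(h,w,u,v,z):=\big(h\exp(te),\ e^{(2+i)t}w,\ e^tu,\ e^tv,\ e^tz\big).
\]
It is free and proper, and the product of $S^3$ with the Euclidean unit sphere is a global slice. So $M:=\mathcal Y/F$ is diffeomorphic to $S^3\times S^{p+q-3}$. The real components of $\theta,Dw,Du,Dv,Dz$ form a basis of the annihilator of the generator of $F$, and $F_t^*g=e^{2t}g$. Hence $g$ descends to an analytic conformal structure on $M$, of signature
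\[
(2,2)+(1,1)+(p-3,q-3)=(p,q).
\]

The flows
\[
\psi_s(h,w,u,v,z):=(h,e^{2s}w,e^{2s}u,v,e^sz),\qquad \psi'_s(h,w,u,v,z):=(h,e^{2s}w,u,e^{2s}v,e^sz)
\]
commute with each other and with $F$, and each multiplies $g$ by $e^{2s}$. So they act conformally on $M$. The flow $\psi$ fixes the points with $w=u=z=0$, where its conformal factor is $e^{2s}$. It therefore preserves no metric in the conformal class, that is, it is essential.

Suppose $M$ were conformally flat. Being closed and simply connected, it would be conformally equivalent to the model $S^p\times S^q$. The generators of $\psi$ and $\psi'$ would then be commuting elements of $\so(p+1,q+1)$. Each has a zero at which its linear part has real eigenvalues, so each has real eigenvalues on $\R^{p+1,q+1}$. The same would hold for their sum. But
\[
\psi_s\psi'_s=F_{2s}R_{-2s},\qquad\text{where}\quad R_t(h,w,u,v,z):=(h\exp(te),e^{it}w,u,v,z).
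\]
So the sum generates a nontrivial periodic flow on $M$, and is a nonzero elliptic element. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Alt} Alt J., Essential parabolic structures and their infinitesimal automorphisms, \emph{SIGMA} \textbf{7} (2011), 039.

\bibitem{Amores} Amores A.M., Vector fields of a finite type $G$-structure, \emph{J. Differential Geom.} \textbf{14} (1979), 1--6.

\bibitem{BiMi} Bierstone E., Milman P.D., Semianalytic and subanalytic sets, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{67} (1988), 5--42.

\bibitem{BM} Biswas I., McKay B., Holomorphic Cartan geometries and rational curves, \emph{Complex Manifolds} \textbf{3} (2016), 145--168.

\bibitem{CM} \v Cap A., Melnick K., Essential Killing fields of parabolic geometries, \emph{Indiana Univ. Math. J.} \textbf{62} (2013), 1917--1953.

\bibitem{CS} \v Cap A., Slov\'ak J., Parabolic geometries I. Background and general theory, Amer. Math. Soc., Providence, RI, 2009.

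\bibitem{Cartan} Cartan \'E., Les syst\`emes de Pfaff \`a cinq variables et les \'equations aux d\'eriv\'ees partielles du second ordre, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{27} (1910), 109--192.

\bibitem{DAmbra} D'Ambra G., Isometry groups of Lorentz manifolds, \emph{Invent. Math.} \textbf{92} (1988), 555--565.

\bibitem{DG} D'Ambra G., Gromov M., Lectures on transformation groups: geometry and dynamics, in Surveys in Differential Geometry, Lehigh Univ., Bethlehem, PA, 1991, 19--111.

\bibitem{Ferrand} Lelong-Ferrand J., Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, \emph{Acad. Roy. Belg. Cl. Sci. M\'em.} \textbf{39} (1971), no.~5.

\bibitem{FrancesRankOne} Frances C., Sur le groupe d'automorphismes des g\'eom\'etries paraboliques de rang 1, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{40} (2007), 741--764.

\bibitem{Frances} Frances C., About pseudo-Riemannian Lichnerowicz conjecture, \emph{Transform. Groups} \textbf{20} (2015), 1015--1022.

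\bibitem{FM} Frances C., Melnick K., Formes normales pour les champs conformes pseudo-riemanniens, \emph{Bull. Soc. Math. France} \textbf{141} (2013), 377--421.

\bibitem{Gromov} Gromov M., Rigid transformations groups, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, Paris, 1988, 65--139.

\bibitem{HS} Hammerl M., Sagerschnig K., Conformal structures associated to generic rank 2 distributions on 5-manifolds: characterization and Killing-field decomposition, \emph{SIGMA} \textbf{5} (2009), 081.

\bibitem{HPS} Hirsch M.W., Pugh C.C., Shub M., Invariant manifolds, Lecture Notes in Math., Vol.~583, Springer, Berlin, 1977.

\bibitem{KN} Kobayashi S., Nomizu K., Foundations of differential geometry, Vol.~I, Interscience, New York, 1963.

\bibitem{KT} Kruglikov B., The D., Jet-determination of symmetries of parabolic geometries, \emph{Math. Ann.} \textbf{371} (2018), 1575--1613.

\bibitem{Melnick} Melnick K., A Frobenius theorem for Cartan geometries, with applications, \emph{Enseign. Math.} \textbf{57} (2011), 57--89.

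\bibitem{MP} Melnick K., Pecastaing V., The conformal group of a compact simply connected Lorentzian manifold, \emph{J. Amer. Math. Soc.} \textbf{35} (2022), 81--122.

\bibitem{Nurowski} Nurowski P., Differential equations and conformal structures, \emph{J. Geom. Phys.} \textbf{55} (2005), 19--49.

\bibitem{Obata} Obata M., The conjectures on conformal transformations of Riemannian manifolds, \emph{J. Differential Geom.} \textbf{6} (1971), 247--258.

\bibitem{PW} Patterson E.M., Walker A.G., Riemann extensions, \emph{Quart. J. Math.} \textbf{3} (1952), 19--28.

\bibitem{Rosenlicht} Rosenlicht M., On quotient varieties and the affine embedding of certain homogeneous spaces, \emph{Trans. Amer. Math. Soc.} \textbf{101} (1961), 211--223.

\bibitem{SW} Sagerschnig K., Willse T., The geometry of almost Einstein $(2,3,5)$ distributions, \emph{SIGMA} \textbf{13} (2017), 004, arXiv:1606.01069.

\bibitem{Schoen} Schoen R., On the conformal and CR automorphism groups, \emph{Geom. Funct. Anal.} \textbf{5} (1995), 464--481.

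\end{thebibliography}
\end{document}
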